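\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title{Equivariant Ideals in the Coefficients of Polynomials\\ of Degree at Most Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{conjecture}{Conjecture}
\newtheorem{MainTh}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{keylemma}{Key Lemma}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Sh{\operatorname{Sh}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\bw{{\textstyle\bigwedge}}
\newcommand\U{\mathbf U}
\newcommand\T{\mathbf T}
\newcommand\X{\mathbf X}
\newcommand\g{\mathfrak g}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cV{\mathcal V}
\newcommand\RG{\mathrm R}
\newcommand\wt{\widetilde}
\newcommand\inc{\subseteq}

\begin{document}
\maketitle

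\begin{abstract}
Let $K$ be a field of characteristic 0, and consider the polynomial ring on the coefficients of $n$ forms of degree at most 4 in $N$ variables. We show that an ideal of this ring that is defined for all $N$, compatibly with linear substitutions, is generated up to substitution by finitely many elements, and that its $i$th syzygies are generated in degrees bounded independently of $N$. More generally, every twisted commutative algebra that is finitely generated in degrees at most 4 is noetherian. The proof depends on showing that a generic quartic of bounded strength either determines some linear forms or splits canonically into tensors built from quadrics, and that finiteness of syzygies descends along the birational extension obtained by adjoining those tensors.
\end{abstract}

\section{Introduction}

We work over a field $K$ of characteristic 0. A twisted commutative algebra is a commutative $K$-algebra with a polynomial action of $\mathrm{GL}_\infty$. The basic example is the polynomial ring on the coefficients of $n$ forms of given degrees in infinitely many variables. Such an algebra is called noetherian if equivariant submodules of finitely generated equivariant modules are finitely generated, where the group may be used in generating. The following analogue of the Hilbert basis theorem is the central problem of the subject (see \cite{NSS1}, and \cite{CDS} for its recent status).

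\begin{conjecture}\label{conj}
Every finitely generated twisted commutative algebra over $K$ is noetherian.
\end{conjecture}

Interest in this conjecture comes in part from Stillman's question on projective dimension. Ananyan and Hochster answered that question for quadrics in \cite{AH1} and in general in \cite{AH2}. Draisma \cite{D}, extending the cubic case \cite{DES}, then proved the set-theoretic form of Conjecture \ref{conj}, and this gave further solutions \cite{ESS,DLL}. Draisma's theorem says that a closed condition on tuples of forms that is preserved by linear substitutions can be defined by finitely many equations, up to substitution. It does not bound the generators of the ideal of all equations, or their syzygies.

Conjecture \ref{conj} is known for algebras generated in degree 1, and more generally for those whose partitions have boundedly many rows \cite{S1}. Nagpal, Sam and Snowden proved noetherianity for a few algebras generated in degree 2, among them the coordinate ring of one quadric \cite{NSS1,NSS2}. These proofs use the multiplicity-free decompositions of the algebras, which are already unavailable for two quadrics. The statement is false in characteristic 2 \cite{G}.

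Here we prove Conjecture \ref{conj} for all algebras generated in degrees at most 4. Degree 4 brings a difficulty that lower degrees do not have. A quadric or cubic of bounded strength vanishes on a linear space of bounded codimension, so it can be studied on a Grassmannian. A quartic such as $q_1q_2+q_3q_4$ need not vanish on any such space, and the quartics of strength at most 3 do not even form a closed set \cite{BBOV}. We deal with this in \S\S\ref{quad}--\ref{key}. We do not settle degrees 5 and higher; \S\ref{higher} explains what is missing.

\section{The Main Results}

Let $\cV$ be the semisimple category of functors $M(V)=\bigoplus_\lambda M_\lambda\otimes S_\lambda(V)$, where $S_\lambda$ is a Schur functor, placed in degree $|\lambda|$. The multiplicity spaces $M_\lambda$ are $\mathbb Z/2$-graded, and the usual sign rule is in force. From now on an \emph{algebra} is a commutative algebra in $\cV$, and its modules and ideals lie in $\cV$. \emph{Finitely generated} means generated by a subobject of finite length. Twisted commutative algebras are the algebras with even multiplicity spaces. The odd ones are needed in the proof.

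Let $\rho(\lambda)$ be the side of the largest square contained in the diagram of $\lambda$, and put $\rho(M)=\sup\{\rho(\lambda):M_\lambda\ne0\}$. If $R$ is a finitely generated algebra, choose $P$ of finite length, in positive degrees, and a map $P\to R$ whose image generates $R$ over $R_0$. We write $H_i(P;M)$ for the homology of the Koszul complex $\bw P\otimes M$. For $R=\Sym(P)$ this is $\Tor_i^R(M,K)$.

\begin{MainTh}
Let $R$ be an algebra that is finitely generated in degrees at most 4. Then $R$ is noetherian. Moreover, if $M$ is a finitely generated $R$-module, then each $H_i(P;M)$ is finitely generated over $R_0$, and
$\rho(H_i(P;M))=O(\sqrt i\,)$.
\end{MainTh}

In terms of ordinary polynomial rings this gives the following.

\begin{MainTh}
Let $P$ be a finite direct sum of Schur functors of degrees between 1 and 4, and let $A_N=\Sym(P(K^N))$. Let $I_N\inc A_N$ be ideals such that every linear map $K^N\to K^{N'}$ carries $I_N$ into $I_{N'}$.
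\begin{enumerate}[(1)]
\item There are finitely many elements of one $I_{N_0}$ whose images under linear maps generate every $I_N$.
\item For each $i$, the degrees occurring in $\Tor_i^{A_N}(A_N/I_N,K)$ have a bound that is independent of $N$.
\end{enumerate}
\end{MainTh}

The $I_N$ need not be radical. The theorem applies, for example, to the ideal of the quartics of strength at most $r$, to the ideal of the tensors of order 4 and partition rank at most $r$, and to the ideal of those $n$-tuples of forms of given degrees at most 4 that generate an ideal of height at most $h$.

The overall plan, which is to compare a module with one having finite syzygies, up to torsion, comes from \cite{NSS1}. Section \ref{gen} adapts the shift and generic freeness theorems of \cite{D,BDES,S3} to algebras with nilpotent elements. Section \ref{basic} is a version of the geometric method of Kempf, Lascoux and Weyman \cite{W}. The principle that independent quadrics behave like variables, used in \S\ref{quad}, is that of \cite{AH1,AH2}.

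\section{Preliminary results}

Objects of $\cV$ can be evaluated on superspaces. All rings, modules and subspaces below are $\mathbb Z/2$-graded, and we suppress the resulting signs. For a superspace $U$ put $(\Sh_UM)(V)=M(U\oplus V)$.

By \cite{BR}, $S_\lambda(K^{r|s})\neq0$ if and only if $\lambda_{r+1}\le s$, and these nonzero representations of $\mathfrak{gl}(r|s)$ are absolutely simple and distinct. Thus $\rho(\lambda)\le r$ exactly when $S_\lambda(K^{r|r})\ne0$. If $S_\nu$ occurs in $S_\lambda\otimes S_\mu$, then $S_\nu(E\oplus E')$ contains $S_\lambda E\otimes S_\mu E'$. Hence
\[
\rho(M\otimes N)\le\rho(M)+\rho(N),\qquad\text{and clearly}\qquad \rho(\lambda)\le\sqrt{|\lambda|}.
\]
We call $M$ \emph{bounded} if $\rho(M)<\infty$.

All complexes will have finitely many nonzero terms in each internal degree. A module or complex $M$ over a finitely generated algebra $R$ is \emph{tame} if $H_i(P;M)$ is zero for $i\ll0$, is finitely generated over $R_0$ for all $i$, and satisfies $\rho(H_i(P;M))=O(\sqrt i\,)$. The algebra $R$ is \emph{tame} if all of its finitely generated modules are tame.

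\begin{lemma}\label{tame}
\begin{enumerate}[(a)]
\item Tameness of $M$ does not depend on $P$. It is unchanged if $R$ is replaced by a finitely generated algebra mapping onto it.
\item If two terms of an exact triangle are tame, so is the third. If $M$ is tame and $W$ has finite length, then $W\otimes M$ is tame.
\item A tame module is finitely generated. So is the kernel of a surjection from a finitely generated module onto a tame module. In particular, tame algebras are noetherian.
\item A finitely generated module $M$ with $\rho(H_i(P;M))=O(\sqrt i\,)$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding redundant generators $P'$ tensors the Koszul homology with $\bw P'$, which gives (a). Parts (b) and (c) follow from the long exact sequence and the graded Nakayama lemma, as $R_0$ is noetherian. For (d), let $E=K^{r|r}$ with $r\ge\rho(H_i(P;M))$. Then $H_i(P;M)(E)$ is Koszul homology over the noetherian ring $R(E)$, so it is finitely generated over $R_0$. Evaluation on $E$ kills no constituent of $H_i(P;M)$.
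\end{proof}

A nonzero algebra is a \emph{domain} if a product of two nonzero ideals is never zero, and $\mathfrak p$ is \emph{prime} if $R/\mathfrak p$ is a domain. A domain may have nilpotent elements. We use two results of Snowden \cite[\S1.3 and \S3]{S2}, the first of which rests on \cite{D}.
\begin{enumerate}[(S1)]
\item The primes of a finitely generated algebra satisfy the ascending chain condition.
\item If $J$ is a nonzero ideal of a domain, then some $J(K^{r|s})$ contains an even element that is not nilpotent.
\end{enumerate}
They are proved there for even multiplicity spaces. Our case follows by passing to the subalgebra $R^{\rm ev}$ formed by the even parts of the $R_\lambda$, which is finitely generated if $R$ is. Indeed, a nonzero ideal $J$ of a domain meets $R^{\rm ev}$ because $J^2\ne0$, and so a strict chain of primes also contracts to a strict chain.

\begin{lemma}[Noetherian induction]\label{ind}
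Let $A$ be a finitely generated algebra, and let $\cC$ be a class of finitely generated algebras containing $K$. Call an ideal $J$ of $A$ good if $C\otimes A/J$ is tame for all $C\in\cC$. Suppose that a prime containing $J_0$ is good whenever all strictly larger ideals are good. Then $J_0$ is good.
\end{lemma}

\begin{proof}
First suppose that all primes containing an ideal $J$ are good. They are finitely generated, by Lemma \ref{tame}(c). Then $J$ contains a finite product of them. Otherwise Zorn's lemma would give an ideal over $J$ that is maximal among those containing no such product, and it would be prime. So a finitely generated $C\otimes A/J$-module has a finite filtration whose factors are finitely generated and killed by good primes. Thus $J$ is good.

If $J_0$ were not good, then by (S1) there would be a maximal prime among those over $J_0$ that are not good. All strictly larger ideals would be good, contrary to the hypothesis.
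\end{proof}

\section{The generic point of a domain}\label{gen}

In this section $R$ is a finitely generated domain. Let $\U=K^{\infty|\infty}$, and let $\g$ be the Lie superalgebra of matrices on $\U$ with finitely many nonzero entries. \emph{Stable} and \emph{invariant} refer to $\g$. Subobjects of $M$ correspond to stable subspaces of $M(\U)$. Let $\Sigma$ be the set of even elements of $R(\U)$ that are not nilpotent.

\begin{lemma}\label{point}
\begin{enumerate}[(a)]
\item If $y\in M(\U)$ is killed by some $h\in\Sigma$, then the submodule generated by $y$ is killed by a nonzero ideal.
\item $\Sigma$ is a multiplicative set of nonzerodivisors. The ring $\Lambda=\Sigma^{-1}R(\U)$ is local, and its only stable ideals are $0$ and $\Lambda$.
\item A finitely generated $\Lambda$-module with a compatible action of $\g$ is free.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\g$ acts by derivations, the elements killed by a power of $h$ form a stable subspace. It contains the finite length subobject $W$ generated by $y$. Say $h\in R(U)$ with $U\subset\U$ finite-dimensional. Some $h^k$ kills $W(U')$, where $U'$ is large, finite-dimensional and independent of $U$. The kernel of $R(V)\otimes W(V')\to M(V\oplus V')$ is a subfunctor in $V$ and $V'$ separately. Composing with the sum map $V\oplus V\to V$ shows that the ideal generated by $h^k$ kills $W$.

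(b) Apply (a) to $M=R$, and use (S2). The nonunits of $\Lambda$ are nilpotent.

(c) Take a minimal set of generators. The coefficients of their relations generate a proper ideal. Applying $\g$ to a relation shows that this ideal is stable, so it is zero.
\end{proof}

Put $M_\Lambda=\Sigma^{-1}M(\U)$, and call $M$ \emph{torsion} if $M_\Lambda=0$. This means that each finitely generated submodule is killed by a nonzero ideal.

\begin{lemma}\label{desc}
Let $C$ be a finitely generated algebra such that $C\otimes R/J$ is tame for every nonzero ideal $J$. Let $M$ be a finitely generated $C\otimes R$-module. Suppose there is a map $M\to F$ to a tame complex in nonnegative cohomological degrees such that $M_\Lambda\to F_\Lambda$ is a quasi-isomorphism. Then $M$ is tame.
\end{lemma}

\begin{proof}
Finitely generated torsion modules are tame by hypothesis. Let $P$ denote generators of $C\otimes R$, and suppose $H_i(P;F)=0$ for $i<-c$. Then $H^q(F)=0$ for $q>c$: in the least internal degree where this failed, we would have $H^q(F)=H_{-q}(P;F)$ for $q>c$.

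The top cohomology $H^q(F)$ is finitely generated, by Nakayama's lemma. If $q>0$ it is torsion, hence tame, and we may truncate $F$. Continuing, we find that $H^0(F)$ is tame. The cokernel of $M\to H^0(F)$ is finitely generated and torsion, so the image is tame. The kernel is therefore finitely generated, and it is torsion as well.
\end{proof}

For $U\subset\U$ finite-dimensional and $h\in\Sigma\cap R(U)$, put $M[U,h]=(\Sh_UM)[1/h]$. These pairs are directed by inclusion and divisibility, with limit
\[
\wt M(V)=\Lambda\otimes_{R(\U)}M(\U\oplus V).
\]
This is a module over $\wt R$. Its part of degree 0 is $M_\Lambda$, and $\g$ acts on it through $\U$. The image of the natural map $M\to\wt M$ is invariant. Let $\delta(M)$ be the least $k\ge-1$ such that some $M[U,h]$ is generated in degrees at most $k$.

\begin{lemma}\label{free}
Let $M$ be a finitely generated $R$-module.
\begin{enumerate}[(a)]
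\item For large $(U,h)$, the module $M[U,h]$ is projective over $R[U,h]$. If $\delta(M)\le0$, it is free on finitely many elements of degree 0.
\item Every stable submodule of $M_\Lambda$ is free and is a direct summand. The map $\wt R\otimes_\Lambda M_\Lambda\to\wt M$ is injective, and it is bijective if $\delta(M)\le0$.
\item If all finitely generated modules with $\delta\le0$ are tame, then $R$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\delta(M)\le0$, then $M_\Lambda$ is finitely generated, hence free. A basis chosen in $M(\U)$ generates $M[U,h]$ for large $(U,h)$. It is independent there because $R(\U)\inc\Lambda$.

In general, write
\[
M(U\oplus V)\otimes_{R(U\oplus V)}R(U)=\bigoplus_\lambda G_\lambda(M)(U)\otimes S_\lambda(V).
\]
The $G_\lambda(M)$ are finitely generated $R$-modules, almost all zero, and $G_\lambda$ is right exact. By Nakayama's lemma, $\delta(M)\le k$ if and only if $G_\lambda(M)$ is torsion for all $|\lambda|>k$. Replacing $V$ by $V'\oplus V$ shows that $G_\mu G_\lambda(M)$ is a sum of modules $G_\nu(M)$ with $|\nu|=|\lambda|+|\mu|$. So if $k=\delta(M)>0$ and $|\lambda|=k$, then $\delta(G_\lambda(M))\le0$.

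The diagonal $U\to U\oplus U$ gives an $R$-linear map
\[
\theta:M\to M'=\bigoplus_{|\lambda|=k}G_\lambda(M)\otimes S_\lambda .
\]
Modulo torsion, $G_\mu(M')$ is zero for $|\mu|>k$ and is $G_\mu(M)$ for $|\mu|=k$. In the latter case $G_\mu(\theta)$ is the identity, since it is induced by the diagonal of $U\oplus V$ followed by the projection to the first $U$ and the second $V$. Hence $\delta(\operatorname{coker}\theta)<k$.

By induction on $k$, both $M'$ and $\operatorname{coker}\theta$ become projective for large $(U,h)$. So does the image of $\theta$, and $(\ker\theta)[U,h]$ is then a direct summand of $M[U,h]$. It equals $N[U,h]$ for a finitely generated submodule $N$. It is generated in degrees less than $k$, because $G_\mu(\theta)$ is injective modulo torsion for $|\mu|\ge k$. The induction hypothesis for $N$ finishes (a).

The same induction proves (c). The modules $M'$ and $\operatorname{coker}\theta$ are tame, so the image is tame. Thus $\ker\theta$ is finitely generated, and $\delta(\ker\theta)<k$.

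For (b), the graded Nakayama lemma shows that a finitely generated projective $R[U,h]$-module is induced from finitely many finitely generated projective $R(U)[1/h]$-modules, tensored with Schur functors. These projective modules become free over $\Lambda$. This gives the statements about $\wt M$. A stable submodule of $M_\Lambda$ is $N_\Lambda$ for some $N\inc M$, and we apply the same remark to $(M/N)[U,h]$ and $N[U,h]$.
\end{proof}

An element of $\wt R$ is \emph{decomposable} if it lies in $\wt R_+^2$. Let $I=\wt R_+/\wt R_+^2$. Then $I_\lambda=(\mathfrak i_\lambda)_\Lambda$, where $\mathfrak i_\lambda$ is the finitely generated $R$-module whose value on $U$ is the multiplicity space of $S_\lambda$ in $(\Sh_UR)_+/(\Sh_UR)_+^2$. Thus Lemma \ref{free} applies to $I_\lambda$, and likewise to $\wt R_\lambda$.

\begin{lemma}\label{poly}
Every $\Lambda$-linear lifting $I\to\wt R_+$ induces an isomorphism $\Sym_\Lambda(I)\to\wt R$.
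\end{lemma}

\begin{proof}
The map is onto. Let $F\neq0$ be an element of the kernel of least degree, in $\Sym_\Lambda(I)(V')$, say. It is a polynomial in variables $x_{\lambda,i}\otimes e_a$, where the $x_{\lambda,i}$ form a basis of $I_\lambda$ and the $e_a$ form a basis of $S_\lambda V'$. Let $k$ be the largest $|\lambda|$ that occurs.

Apply the diagonal $V'\to V'\oplus V$, where $V$ is a second copy of $V'$. Take the part of degree $k$ in $V$, modulo products of elements of positive degree in $V$. For $|\lambda|=k$ and each $a$ we obtain
\[
\sum_i\frac{\partial F}{\partial(x_{\lambda,i}\otimes e_a)}\;x_{\lambda,i}=0\qquad\text{in }\ \wt{\mathfrak i_\lambda}(V').
\]
By Lemma \ref{free}(b) these partial derivatives vanish in $\wt R$. By minimality they vanish as polynomials, which is impossible in characteristic 0.
\end{proof}

We shall regard elements of $\wt R$ as forms on $\U$. The sum map $\U\oplus\U\to\U$ induces $\varepsilon:\wt M(\U)\to M_\Lambda$, which is multiplicative when $M=R$. So $x\in\wt M_\lambda$ determines a map $S_\lambda(\U)\to M_\Lambda$. This assignment is $\g$-equivariant. It is also injective, as one sees by restricting to a complement of a space $U$ over which $x$ is defined.

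Write $\wt R^{(n)}=\Hom(V^{\otimes n},\wt R)$. Its elements are thus $n$-linear forms on $\U\otimes\Lambda$, and substituting a vector for one argument gives an element of $\wt R^{(n-1)}$. We record three facts.
\begin{enumerate}[(F1)]
\item The map $\varepsilon$ embeds $\wt M^{\g}(\U)$ in $M_\Lambda$, since its kernel is stable and so is a subobject. Hence $M\to\wt M^{\g}$ has torsion kernel and cokernel.
\item If $N\inc\wt R_\lambda$ is finitely generated and stable, then evaluation $S_\lambda(\U)\otimes\Lambda\to N^*$ is onto. For its cokernel is free, and a functional on the cokernel is an element of $N$ that vanishes identically.
\item Let $F,F'$ be $\Lambda$-modules with $\g$-action, with $F'$ free, and let $N\inc F\otimes_\Lambda F'$ be finitely generated and stable. The coordinates of elements of $N$ in a basis of $F'$ span a finitely generated stable submodule of $F$. We call it the \emph{content} of $N$.
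\end{enumerate}

\begin{lemma}\label{var}
Suppose that $R=R'\otimes S$, where $S=\Sym(Q)$ with $Q$ of finite length in positive degrees. If $R'$ and all proper quotients of $R$ are tame, then $R$ is tame.
\end{lemma}

\begin{proof}
By Lemma \ref{free} it is enough to treat a finitely generated $M$ with $M[U,h]$ free on elements of degree 0. Since $K$ is infinite, there is an even functional $\varphi:Q(U)\to K$ at which $h$ specializes to an element $h_0\in R'(U)$ that is not nilpotent.

Let $U'$ be a second copy of $U$. Define $\sigma:\Sh_{U'}R\to R$ on $R'(U'\oplus V)$ by the projection to $V$. On $Q(U'\oplus V)$ let it be $\varphi$ on $Q(U')$, the identity on $Q(V)$, and zero on the mixed terms. Put $M'=\Sh_{U'}M\otimes_\sigma R$. The natural map $M\to M'$ becomes an isomorphism on applying $[U,h]$, since both sides are then free on the same basis. By Lemma \ref{desc} it suffices to show that $M'$ is tame.

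Let $h'\in R(U'\oplus U)$ be the image of $h$ under the diagonal. The diagonal is a direct summand, so $M(U'\oplus U\oplus V)[1/h']$ is free. Hence $M'(U\oplus V)[1/\sigma(h')]$ is free. Also $\sigma(h')\equiv h_0$ modulo $QR$. Therefore, with $N=M'/QM'$ and the $Q$-adic filtration, the surjection $N\otimes S\to\operatorname{gr}M'$ becomes an isomorphism on inverting $h_0$. Its kernel lies in $N_t\otimes S$, where $N_t$ is the $R'$-torsion submodule of $N$.

Now $N_t$ is finitely generated, as $R'$ is noetherian. So $\operatorname{gr}M'$ is an extension of the tame module $(N/N_t)\otimes S$ by a finitely generated torsion module, and it is tame. The filtration is finite in each degree, so the spectral sequence of the filtered Koszul complex shows that $M'$ is tame.
\end{proof}

\section{The basic step: restriction to the kernel of the linear forms}\label{basic}

Fix $E=K^{r|s}$. Consider the spaces $\T=E\oplus V$, with the linear maps $E\oplus V\to E\oplus V'$ that carry $V$ into $V'$. Let $\cP$ be the category of strict polynomial superfunctors on this category. Thus $V$ is a subobject of $\T$ in $\cP$, with quotient $E$. The category $\cP$ takes the place of equivariant sheaves on a Grassmannian.

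Under block diagonal maps an object decomposes as $G=\bigoplus G_{\lambda\mu}\otimes S_\lambda V\otimes S_\mu E$, where $\mu$ runs over the partitions with $S_\mu E\ne0$. The filtration by degree in $V$ has these terms as its factors. We define $\rho(G)$ using the partitions $\lambda$.

For a fixed space $V_0$, the representable and corepresentable objects of degree $t$ are
\[
\Sym^t(E^*\otimes\T\ \oplus\ V_0^*\otimes V)\qquad\text{and}\qquad \Sym^t(E^*\otimes E\ \oplus\ V_0^*\otimes\T),
\]
with $E^*$ and $V_0^*$ constant. By Yoneda's lemma and Cauchy's formula, when $S_\mu E\neq0$ we have
\[
\Hom(S_\lambda V\otimes S_\mu\T,\,G)=G_{\lambda\mu},\qquad
\Hom(G,\,S_\lambda\T\otimes S_\mu E)=G_{\lambda\mu}^*.
\]
This supplies enough projectives and injectives.

Let $\Gamma:\cP\to\cV$ be the right adjoint of $M\mapsto M(\T)$. The second formula, with the adjunction between direct sum and diagonal, gives $\Gamma(S_\lambda\T\otimes S_\mu E)=S_\lambda\otimes S_\mu$ when $S_\mu E\ne0$. Consequently $M(\T)$ is injective, $\Gamma(M(\T))=M$, and $\RG\Gamma(M(\T)\otimes G)=M\otimes\RG\Gamma(G)$.

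The map $\T\to E\oplus\T$, $t\mapsto(\bar t,t)$, embeds $G$ in the injective object $G(E\oplus\T)$. In each total degree the cokernel has lower degree in $V$. Iterating gives a functorial injective resolution that is finite in each degree and respects module structures. So if $G$ is an $A(\T)$-module, $\RG\Gamma(G)$ is a complex of $A$-modules, and there is a convergent spectral sequence
\begin{equation}\label{ss}
\RG^j\Gamma\bigl(H_i(P(\T);G)\bigr)\ \Longrightarrow\ H_{i-j}(P;\RG\Gamma(G)).
\end{equation}

We need one computation from the literature. Let $I_{a\times b}\subset\Sym(V\otimes W)$ be the ideal generated by the summand of rectangular shape $a\times b$. It is the sum of the $S_\mu V\otimes S_\mu W$ with $\mu\supseteq a\times b$ \cite{DEP}. The formula of Raicu and Weyman \cite[Theorem 3.1]{RW} has the following immediate consequence. If $S_\alpha V\otimes S_\beta W$, with $|\beta|=k$, occurs in $\Tor_i(I_{a\times b},K)$, then for some $q\ge0$
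\begin{equation}\label{rw}
\beta\supseteq(a+q)\times(b+q)\qquad\text{and}\qquad k-i\le ab+(a+b-2)q.
\end{equation}

\begin{lemma}\label{amp}
There is a constant $c$, depending only on $E$, such that $\RG^j\Gamma(S_\lambda V\otimes S_\mu E)$ vanishes for $j>c(\rho(\lambda)+1)$. For every $j$ it has finite length and satisfies $\rho\le\rho(\lambda)+c$.
\end{lemma}

\begin{proof}
The Schur complex of $\T\to E$ is an injective resolution of $S_\lambda V$, with terms $S_{\lambda/\nu}\T\otimes S_{\nu'}E$. Tensor it with $S_\mu E$ and apply $\Gamma$. The terms obtained are finite sums of objects $S_\alpha\otimes S_\beta$ with $\alpha\inc\lambda$ and $S_\beta E\ne0$. This proves the second assertion.

Next, $\bw^k(V\otimes W)=\bigoplus_{|\lambda|=k} S_\lambda V\otimes S_{\lambda'}W$ has an injective resolution with terms $\bw^{k-j}(\T\otimes W)\otimes\Sym^j(E\otimes W)$. Applying $\Gamma$ gives the degree $k$ part of the Koszul complex of $\Sym(V\otimes W)/I_{a\times b}$, where $a=r+1$ and $b=s+1$. So $\RG^j\Gamma(S_\lambda V)$ is the multiplicity of $S_{\lambda'}W$ in $\Tor_{k-j}$ of this quotient. By \eqref{rw} it vanishes for $j>ab+(a+b)\rho(\lambda)$.

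Finally, the Schur complex of $V\to\T$ is a left resolution of $S_\mu E$ whose $i$th term is a sum of objects $S_{\mu/\nu}\T\otimes S_{\nu'}V$ with $|\nu|=i$. So we have vanishing for $j$ greater than the maximum over $i\ge0$ of $ab+(a+b)(\rho(\lambda)+\sqrt i\,)-i$.
\end{proof}

Below we write $P(\T)=P(E)\oplus P^+(V)$, where $P^+$ has positive degree in $V$.

\begin{lemma}\label{bdd}
If $B$ is a finitely generated bounded algebra and $M$ is a finitely generated $B$-module, then $H_i(P;M)$ is finitely generated over $B_0$ and lies in degrees $O(i)$.
\end{lemma}

\begin{proof}
The module $M$ is bounded, so $M=\RG\Gamma(M(E))$ for large $E$. The object $H_i(P(\T);M(E))$ has a filtration with factors $\bw^{i-k}(P^+)\otimes H_k(P(E);M(E))$. The Koszul homology of $M(E)$ on the even part of $P(E)$ is a finitely generated $B_0$-module, because odd generators are nilpotent. So $H_k(P(E);M(E))$ is finitely generated over $B_0$ and lies in degrees $O(k)$.

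Thus $H_i(P(\T);M(E))$ lies in degrees $O(i)$, and $\RG\Gamma$ preserves degrees. By Lemma \ref{amp}, only terms with $j=O(\sqrt i\,)$ occur in \eqref{ss}. So only finitely many terms, all with $i=O(n)$, contribute to $H_n(P;M)$.
\end{proof}

Now let $D$ be a finitely generated domain, with generic point $\Lambda$. Let $L\inc\wt D^{(1)}$ be a nonzero finitely generated stable module of linear forms. Let $Z$ be the kernel of the surjection $\U\otimes\Lambda\to L^*$, and choose $E$ with $E\otimes\Lambda\cong L^*$.

For a supercommutative $\Lambda$-algebra $\Lambda'$, call an even linear map $g:\T\otimes\Lambda'\to\U\otimes\Lambda'$ \emph{admissible} if $g(V)\inc Z\otimes_\Lambda\Lambda'$. It induces a homomorphism $D(\T)\to D(\U)\otimes\Lambda'\to\Lambda'$. The elements killed by all of these homomorphisms form an ideal $\mathfrak b$ of $D(\T)$ in $\cP$. Put $\cO=D(\T)/\mathfrak b$. We may also regard $\cO$ as a quotient of the algebra $\Sh_ED$.

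Since $\Lambda$ is local, $Z$ has a complement spanned by basis vectors of $\U$. So there is an admissible isomorphism $g_0$ with $V=\U$ and $\Lambda'=\Lambda$.

\begin{prop}\label{flag}
Let $C$ be a finitely generated algebra. If $\Sh_EC\otimes\cO$ is tame, and $C\otimes D/J$ is tame for every nonzero ideal $J$, then $C\otimes D$ is tame.
\end{prop}

\begin{proof}
Let $A=C\otimes D$, let $M$ be a finitely generated $A$-module, and put $G=M(\T)/\mathfrak bM(\T)$. We show that Lemma \ref{desc} applies to $M\to\RG\Gamma(G)$.

\emph{The complex $\RG\Gamma(G)$ is tame.} By hypothesis $H_i(P^+;G)$ is finitely generated over $A(E)$, with $\rho=O(\sqrt i\,)$. Taking further Koszul homology on the finite-dimensional space $P(E)$, we find that $H_i(P(\T);G)$ is finitely generated over $A_0$, with $\rho=O(\sqrt i\,)$. Now apply Lemma \ref{amp} and \eqref{ss}, as in the preceding proof.

\emph{The kernel $N$ of $M\to\Gamma(G)$ is torsion.} We have $N(\T)\inc\mathfrak bM(\T)$. Transporting this by $g_0$ shows that the injection $N_\Lambda\to M_\Lambda$ is zero.

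\emph{The cokernel and the higher cohomology are torsion.} Let $Z_0\inc V\otimes D$ be the submodule with $Z_0(\U)=Z\cap(\U\otimes D(\U))$. Then
\begin{equation}\label{z}
\text{the image of $Z_0(\T)$ in $\T\otimes\cO$ lies in $V\otimes\cO$.}
\end{equation}
Indeed, the $E$-coordinates of an element of $Z_0(\T)$ vanish at every admissible $g$ that induces an isomorphism $E\otimes\Lambda'\to L^*\otimes_\Lambda\Lambda'$. Such $g$ are schematically dense in the affine space of admissible maps.

Let $\xi:W\to\RG^j\Gamma(G)$ be a map with $W$ simple; equivalently, $\xi\in\operatorname{Ext}^j(W(\T),G)$. Choose a surjection $\pi:\Pi\to W(\T)$, where $\Pi$ is a finite sum of projectives $S_\lambda V\otimes S_\mu\T$. Let $\Pi'\in\cV$ be the corresponding sum of the $S_\lambda\otimes S_\mu$, so that $\Pi\inc\Pi'(\T)$. As $W(\T)$ is injective, $\pi$ extends to a map $\Pi'\to W$.

Let $\Pi_D\inc\Pi'\otimes D$ be the image of the sum of the modules $S_\lambda(Z_0)\otimes S_\mu$, where $S_\lambda(Z_0)$ is formed over $D$. The map $\Pi_D\to W\otimes D$ has torsion cokernel, because $g_0$ identifies its localization with $\pi\otimes\Lambda$. By \eqref{z}, the map $\Pi_D(\T)\to W(\T)\otimes\cO$ factors through $\pi\otimes\cO$. Consider the composite
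\[
\Pi_D\to W\otimes D\to\RG^j\Gamma(G).
\]
If $j>0$ it is zero, since $\pi^*\xi=0$. If $j=0$, then $\xi\pi$ lifts to a map $\Pi\to M(\T)$, and this extends to a map $\Pi'\to M$. So in that case the composite lands in the image of $M$. Thus $\xi(W)$ generates a torsion submodule of $\RG^j\Gamma(G)$ when $j>0$, and of the cokernel when $j=0$.
\end{proof}

\section{Algebras of quadric type}\label{quad}

We now use polynomial functors of three spaces $\X=(X_1,X_+,X_-)$, together with the exact substitution $\X(V)=(V,\Sym^2V,\bw^2V)$.

An algebra has \emph{quadric type} if it is a quotient of $\cB(\X(V))$, where $\cB$ is a finitely generated algebra in functors of $\X$ with the following property: for some triple $(E_1,E_+,E_-)$ of finite-dimensional superspaces, no constituent of $\cB$ vanishes on that triple. The \emph{quadric rank} is the least possible total dimension of $E_+\oplus E_-$. There is no restriction on the degrees of the generators.

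Algebras that are finitely generated in degrees at most 2 have quadric type. The class is closed under quotients and tensor products. It is also closed under $\Sh_U$ for finite-dimensional $U$, which replaces $\cB$ by
\[
\cB'(\X)=\cB\bigl(U\oplus X_1,\ \ \Sym^2U\oplus(U\otimes X_1)\oplus X_+,\ \ \bw^2U\oplus(U\otimes X_1)\oplus X_-\bigr).
\]
For $\cB'$ we may keep $E_\pm$ and replace $E_1$ by $E_1\oplus U\otimes(E_+\oplus E_-)$. This is because $S_\alpha X$ can occur in $S_\beta(U\otimes X)$ only if $S_\beta X$ occurs in $S_\alpha(U\otimes X)$.

\begin{lemma}\label{struct}
Let $R$ be a domain that is a quotient of $\cB(\X(V))$ as above. For $a\in\{1,+,-\}$ there is a stable submodule $N^a\inc\Hom(X_a(V),\wt R)$, whose even and odd ranks are at most those of $E_a$, with the following property. The map $\cB(\X(V))\to\wt R$ is obtained by substitution from a homomorphism
\[
\cB\to\Sym_\Lambda\Bigl(\bigoplus_aN^a\otimes X_a\Bigr)
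\]
with invariant image. Moreover, $\wt R$ is generated over $\Lambda$ by $\wt R^{(1)}$, $N^+$ and $N^-$.
\end{lemma}

\begin{proof}
The multilinear elements of $\cB$ give invariant $\Lambda$-valued forms whose arguments lie in the spaces $X_a(\U)$. Fixing all arguments but one, of type $a$, gives an element of $\Hom(X_a(V),\wt R)$. Let $N^a$ be the span of these elements. It is stable, hence free.

Since $N^a$ is free and embeds in the linear forms on $X_a(\U)$, its $n$th tensor power embeds in the $n$-linear forms. A product of $n$ of the spanning elements is a partial evaluation of an element of $\cB$. So it vanishes on the $S_\mu$-isotypic part of $X_a(\U)^{\otimes n}$ whenever $S_\mu E_a=0$. Thus $S_\mu(N^a)=0$ for such $\mu$. If $E_a=K^{r|s}$, the choice $\mu=(r+1)\times(s+1)$ bounds the ranks.

By (F2), each of the multilinear forms above factors uniquely through a tensor product of the modules $(N^a)^*$. This gives the homomorphism. Finally, $\wt R$ is generated by partial evaluations, at vectors of $\U$, of the multilinear elements of $R$. These are polynomials in elements of $N^\pm$, linear forms and scalars.
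\end{proof}

\begin{prop}\label{qtame}
Every algebra of quadric type is tame.
\end{prop}

\begin{proof}
We use induction on the quadric rank. By Lemma \ref{ind} with $\cC=\{K\}$, we may assume that $R$ is a domain whose proper quotients are tame. Choose $\cB$ and $E_\pm$ realizing its quadric rank.

\medskip\noindent\textbf{Case 1: $N^+$ or $N^-$ contains a nonzero decomposable element.} Say $N^+$ does. Its decomposable elements form a stable direct summand $N'\ne0$, which we view inside $\wt R^{(1)}\otimes_\Lambda\wt R^{(1)}$ by Lemma \ref{poly}. Let $L$ be its content, and define $Z$, $E$ and $\cO$ as in \S\ref{basic}. The forms in $N'$ vanish on $Z$.

The algebra $\cO$ is a quotient of $\cB'(\X(V))$, with $U=E$. Let $g$ be admissible. In the resulting homomorphism from $\cB'(\X(V))$, the variable $X_+(V)=\Sym^2V$ enters only through a linear map to $(N^+/N')^*\otimes_\Lambda\Lambda'$. Let $E'_+$ have the rank of $N^+/N'$. Then the constituents of $\cB'$ that vanish for $X_+=E'_+$ form an ideal whose image lies in $\mathfrak b$. So $\cO$ has smaller quadric rank than $R$, and it is tame. Apply Proposition \ref{flag} with $C=K$.

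\medskip\noindent\textbf{Case 2: neither does.} By Lemmas \ref{poly} and \ref{struct}, $\wt R=\mathcal S(\X(V))$ as an algebra with $\g$-action, where
\[
\mathcal S=\Sym_\Lambda\bigl(\wt R^{(1)}\otimes X_1\ \oplus\ N^+\otimes X_+\ \oplus\ N^-\otimes X_-\bigr).
\]
Let $M$ be finitely generated with $\delta(M)\le0$. Then $\wt M=\wt R\otimes_\Lambda M_\Lambda$. Hence $\wt M^\g$ is obtained by substitution from the $\cB$-module $(\mathcal S\otimes_\Lambda M_\Lambda)^\g$. This module has a finitely generated submodule $\mathcal M$ such that $M'=\mathcal M(\X(V))$ contains the image of $M$.

Setting the three variables equal makes $\cB$ a bounded algebra. So, by Lemma \ref{bdd}, the $i$th Koszul homology of $\mathcal M$ is finitely generated over $\cB_0$ and lies in degrees $O(i)$. Substitution commutes with Koszul homology and at most doubles degrees. Thus $M'$ is tame. By (F1) and Lemma \ref{desc}, $M$ is tame, and Lemma \ref{free}(c) completes the proof.
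\end{proof}

\section{Key behavior of quartics and the proof of the main theorems}\label{key}

The next result describes a quartic to which the basic step does not apply. The extension $D'$ that it produces need not be module-finite over $D$. Part (c) is what replaces finiteness.

\begin{keylemma}
Let $D=\Sym(Q)/\mathfrak p$, where $Q$ is simple of degree $d\in\{3,4\}$ and $\mathfrak p$ is a nonzero prime. Suppose that $\wt D^{(1)}$ has no nonzero finitely generated stable submodule. If $d=3$, then $D=K$. If $d=4$, there is an algebra $D'\supseteq D$, finitely generated over $K$ in degree 4, such that:
\begin{enumerate}[(a)]
\item $D'$ has quadric type;
\item $D'/D$ is a torsion $D$-module;
\item $\overline D=D'/D_+D'$ is bounded.
\end{enumerate}
\end{keylemma}

\begin{proof}
Let $\mathfrak l$ be the ideal of $\wt D$ generated by $\wt D_1$. We claim:
\begin{equation}\label{dag}
\text{a finitely generated stable submodule of $\mathfrak l^{(n)}$ is zero.}
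\end{equation}
Otherwise it lies in some $\mathfrak l^m$, with $m\geq1$, and has nonzero image in $\mathfrak l^m/\mathfrak l^{m+1}$. By Lemma \ref{poly}, the multilinear part of this quotient is equivariantly a direct sum of modules $\wt D^{(1)}\otimes_\Lambda F'$ with $F'$ free. Taking a content contradicts the hypothesis.

Let $f\in\wt D^{(d)}$ be the invariant form given by a projection $V^{\otimes d}\to Q$. The multiplicity space of $Q$ in $I=\wt D_+/\wt D_+^2$ is free, and it is generated by the class of $Q$. If it were nonzero, Lemma \ref{poly} would give $\mathfrak p=0$. So $f$ is decomposable. If $d=3$, this puts $f$ in $\mathfrak l$, and $f=0$ by \eqref{dag}.

Let $d=4$, and let $B\inc\wt D$ be the $\Lambda$-subalgebra generated in degrees at most 2. The class of $f$ modulo $B$ lies in a sum of four copies of $\wt D^{(1)}\otimes_\Lambda I^{(3)}$. Its contents are zero, so $f\in B^{(4)}$.

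By Lemma \ref{poly} there is a unique $\Lambda$-linear derivation $\partial:B\to B\otimes_\Lambda I_2$ that kills $B_1$ and is the projection $B_2\to I_2$ in degree 2. It is equivariant. For each two-element set $S$ of arguments, it gives an invariant element
\[
\partial_Sf\in B^{(2)}\otimes_\Lambda I^{(2)},
\]
in which the second factor takes the arguments in $S$. Let $N\inc B^{(2)}$ be the sum of the contents of these elements and of the transposes of those contents. The kernel of $N\to I^{(2)}$ is a stable summand of $N$ contained in $\mathfrak l$. By \eqref{dag}, $N$ maps isomorphically onto a stable summand $\overline N$ of $I^{(2)}$.

Modulo $\mathfrak l$, the form $f$ is uniquely a sum of three tensors $\bar\psi_\pi\in I^{(2)}\otimes_\Lambda I^{(2)}$, one for each division $\pi$ of its arguments into two pairs. If $\pi=\{S,S'\}$, then $\bar\psi_\pi$ is the image both of $\partial_Sf$ and of $\partial_{S'}f$. So it lies in $\overline N\otimes_\Lambda\overline N$. Let $\psi_\pi\in N\otimes_\Lambda N$ be its unique lifting, which is invariant. By \eqref{dag} once more,
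\begin{equation}\label{split}
f=\psi_{12|34}+\psi_{13|24}+\psi_{14|23}.
\end{equation}
Let $D'\inc\wt D^\g$ be the $K$-algebra generated by the three $\psi_\pi$. It contains $D$, and (F1) gives (b). Split $N$ into its symmetric and skew parts $N^\pm$. The tensors $\psi_\pi$ generate a subalgebra of $\Sym_\Lambda(N^+\otimes X_+\oplus N^-\otimes X_-)$ that maps onto $D'$ after substitution. As $N$ has finite rank, this gives (a).

By Proposition \ref{qtame}, $\overline D$ is noetherian. So it has a finite filtration by finitely generated modules over its prime quotients, and for (c) it suffices to show that each prime quotient $R$ is bounded. By Lemma \ref{struct}, $\wt R$ is generated in degrees at most 2, and the image of each $\psi_\pi$ lies in $\wt R^{(2)}\otimes\wt R^{(2)}$, with the arguments paired by $\pi$. These three images sum to zero, by \eqref{split}.

Apply the six maps $\partial_S$ for $\wt R$. Each sees only one of the three terms. They show that each $\psi_\pi$ becomes zero when either of its factors is reduced modulo decomposable elements. Hence each $\psi_\pi$ is a polynomial in finitely many linear forms. The subalgebra of $\wt R$ generated by $\wt R_0$ and those linear forms is bounded, and it contains $R$.
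\end{proof}

To use part (c) we need one more estimate. Its proof is a variant of Kelly's argument on maps that vanish in homology \cite{Ke}.

\begin{lemma}\label{ghost}
Let $S=\Sym(W)$, with $W$ of finite length in positive degrees, and suppose that $S/\mathfrak a$ is bounded. Let $F$ be a complex of $S$-modules in nonnegative homological degrees whose homology is killed by $\mathfrak a$. If $\rho(H_i(W;F))=O(\sqrt i\,)$, then $\rho(H_i(F))=O(\sqrt i\,)$.
\end{lemma}

\begin{proof}
Replace $F$ by its minimal free resolution, so that $F_k=H_k(W;F)\otimes S$. By Lemma \ref{bdd}, $\mathfrak a$ has a free resolution $G$ with $G_k$ generated in degrees at most $c(k+1)$, for some $c$. Let $\varphi:G\to S$ be the map induced by the inclusion.

If $\mathfrak aH=0$, then $\varphi\otimes_SH=0$. So in the derived category the map $G\otimes_S\tau_{\ge j}F\to\tau_{\ge j}F$ factors through $\tau_{\ge j+1}F$. Hence $G^{\otimes(i+1)}\otimes_SF\to F$ is zero on $H_i$, and $H_i(F)$ embeds in the $i$th homology of its cone. That cone is an iterated extension of the complexes
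\[
G^{\otimes j}\otimes_SF\otimes_SS/\mathfrak a,\qquad0\le j\le i.
\]
In homological degrees at most $i$, the complex $G^{\otimes j}$ is generated in degrees at most $2ci$. Therefore
\[
\rho(H_i(F))\le\sqrt{2ci}+\max_{k\le i}\rho(H_k(W;F))+\rho(S/\mathfrak a).\qedhere
\]
\end{proof}

\begin{prop}\label{birat}
Let $D\inc D'$ be as in the Key Lemma, and let $C$ be a finitely generated algebra. Suppose that $C\otimes D'$ is tame, and that $C\otimes\overline D\otimes D/J$ is tame for every nonzero ideal $J$ of $D$. Then $C\otimes D$ is tame.
\end{prop}

\begin{proof}
Let $M$ be a finitely generated $C\otimes D$-module, and put $M'=M\otimes_DD'$. Let $W=D'_4$. Let $F_0$ be the image of $M$ in $M'$, and put $F_c=F_0+WF_0+\dots+W^cF_0$. These $C\otimes D$-submodules exhaust $M'$.

A homogeneous polynomial of degree $k$ in $W$ that vanishes in $\overline D$ lies in $QW^{k-1}$, because $Q$ and $W$ both have degree 4. It therefore carries $F_c$ into $F_{c+k-1}$. So
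\[
N=\bigoplus_{c\ge1}F_c/F_{c-1}
\]
is a finitely generated module over $C\otimes\overline D\otimes D$. By part (b) of the Key Lemma, there is a nonzero ideal $J$ with $JW\inc D$. It kills $N$. Thus $N$ is a tame module over $C\otimes\overline D\otimes D/J$.

Let $P$ denote generators of $C\otimes D$. The Koszul complexes $\bw P\otimes M'$ and $\bw P\otimes N$ are complexes of $\Sym(W)$-modules, and their homology is a module over the bounded algebra $\overline D$. Their Koszul homology on $W$ is $H_*(P\oplus W;M')$ and $H_*(P\oplus W;N)$, respectively. As $M'$ and $N$ are tame, Lemma \ref{ghost} gives
\[
\rho(H_i(P;M'))=O(\sqrt i\,)\qquad\text{and}\qquad\rho(H_i(P;N))=O(\sqrt i\,).
\]
Every constituent of $H_i(P;M'/F_0)$ occurs in $H_i(P;N)$. The long exact sequence now gives $\rho(H_i(P;F_0))=O(\sqrt i\,)$. Since $F_0$ is finitely generated, it is tame by Lemma \ref{tame}(d). Finally, $M\to F_0$ has torsion kernel, so $M$ is tame by Lemma \ref{desc}.
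\end{proof}

\begin{proof}[Proof of Main Theorem 1]
We show that $B\otimes\Sym(Y)$ is tame whenever $B$ has quadric type and $Y$ is a finite sum of simple objects of degrees 3 and 4. The algebras in the theorem are quotients of these. For $Y=0$ this is Proposition \ref{qtame}.

Otherwise let $d$ be the largest degree in $Y$. We use induction, first on $d$ and then on the number of simple summands of degree $d$. Let $\cC$ be the class of quotients of the algebras $B'\otimes\Sym(Y')$ of the same kind in which $Y'$ has degree at most $d$ and fewer summands of degree $d$ than $Y$. All members of $\cC$ are tame. The class is closed under shifts, and under tensoring with algebras of quadric type or with algebras finitely generated in degrees less than $d$.

\medskip\noindent\textbf{Step 1: if $Q$ is simple of degree $d$, $J_0\ne0$ and $C\in\cC$, then $C\otimes\Sym(Q)/J_0$ is tame.} By Lemma \ref{ind}, it suffices to treat $D=\Sym(Q)/\mathfrak p$ with $\mathfrak p\neq0$ prime, assuming that $C\otimes D/J$ is tame for all $J\ne0$ and all $C\in\cC$.

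Suppose that $\wt D^{(1)}$ has no nonzero finitely generated stable submodule. Then the Key Lemma applies. If $d=3$, then $D=K$. If $d=4$, then $C\otimes D'$ and $C\otimes\overline D$ lie in $\cC$, and we use Proposition \ref{birat}.

Suppose instead that $L$ is such a submodule, and define $Z$, $E$ and $\cO$ as in \S\ref{basic}. We have $L=N_\Lambda$ for a submodule $N$ of the $D$-module $U\mapsto\Hom(V,\Sh_UD)$. Let $J$ be the image of the map $N\otimes V\to D$ induced by the sum map. It is a nonzero ideal, since the forms in $L$ do not all vanish.

An admissible $g$ sends $N(V)$ into $L\otimes_\Lambda\Lambda'$ and $V$ into $Z\otimes_\Lambda\Lambda'$. So it kills $J(V)$. Thus $\cO$ is a quotient of $\Sym(\Sh_EQ/Q)\otimes D/J$. As $\Sh_EQ/Q$ has degree less than $d$, the algebra $\Sh_EC\otimes\Sym(\Sh_EQ/Q)$ lies in $\cC$. Hence $\Sh_EC\otimes\cO$ is tame, and Proposition \ref{flag} applies.

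\medskip\noindent\textbf{Step 2: $B\otimes\Sym(Y)$ is tame.} By Lemma \ref{ind}, now with the class $\{K\}$, it suffices to treat a prime quotient $R$ whose proper quotients are tame. Let $Q$ be a summand of $Y$ of degree $d$ and shape $\lambda$. Let $f_0,\ldots,f_m\in\wt R_\lambda$ be given by the summands of $Y$ of that shape. The image of $B$ in $R$ is a domain, so by Lemma \ref{struct} it contributes to $\wt R$ only generators of degree at most 2. Hence the classes of the $f_i$ span $I_\lambda$.

If they form a basis, then Lemma \ref{poly} gives $R=R'\otimes\Sym(Q)$, where $R'\in\cC$ is generated by $B$ and the other summands of $Y$. Then $R$ is tame by Lemma \ref{var}.

Otherwise, take a relation $\sum t_if_i\equiv0$ in $I_\lambda$ with minimal support. Discard the other indices and renumber. The coefficients of $f_0$ in relations with this support form a nonzero stable ideal, so we may take $t_0=1$. Applying $\g$ gives relations with smaller support. So the $t_i$ are invariant. Each generates a stable ideal, and so is an even unit.

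For a nonempty set $T\inc\{0,\ldots,m\}$, let $R_T\inc\wt R^\g$ be generated by $R$ and the ratios $t_i/t_j$ with $j\in T$. Fix $j\in T$. Among the generators of $R_T$ we may replace $f_j$ by $f=\sum_i(t_i/t_j)f_i$. Choose the parity of $Q$ to be that of $f$.

Since $f$ is decomposable, it lies in a $K$-subalgebra of $\wt R$ that is finitely generated in degrees less than $d$. Evaluated on $K^{n|n}$, that subalgebra has $O(n^{d-1})$ generators. On the other hand, $\Sym(Q)(K^{n|n})$ contains a polynomial ring whose number of variables grows like $n^d$. So the map $\Sym(Q)\to R_T$ defined by $f$ has a nonzero kernel. By Step 1, $R_T$ is tame.

Let $M$ be a finitely generated $R$-module. The modules $M\otimes_RR_T$ are the sections of a quasi-coherent sheaf on the standard charts of $\mathbb P^m_{R_0}$ and their intersections. Let $F$ be its \v Cech complex. By the tameness of the $R_T$, the Koszul homology sheaves are coherent, with finitely many constituents $S_\lambda$ and with $\rho=O(\sqrt i\,)$. Serre's finiteness theorem shows that $F$ is tame. By (F1) we have $(R_T)_\Lambda=\Lambda$, so $F_\Lambda$ is the cochain complex of a simplex with coefficients in $M_\Lambda$. Lemma \ref{desc} shows that $M$ is tame.
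\end{proof}

\begin{proof}[Proof of Main Theorem 2]
The $I_N$ are the values of an ideal $I$ of $\Sym(P)$. It is generated by a subobject of finite length, which gives (1). Each $H_i(P;\Sym(P)/I)$ has finite length, and its value on $K^N$ is $\Tor_i^{A_N}(A_N/I_N,K)$. This gives (2).
\end{proof}

\section{The question in higher degree}\label{higher}

The bound $d\le4$ was used only through the Key Lemma. To prove Conjecture \ref{conj} in full, it would therefore suffice to carry out Step 1 for those $D$ of higher degree for which $\wt D^{(1)}$ has no nonzero finitely generated stable submodule.

The splitting \eqref{split} has no direct analogue in degree 5. In a quintic $q_1c_1+q_2c_2$, with quadrics $q_i$ and cubics $c_i$, the pair $(c_1,c_2)$ can be changed by $(\ell q_2,-\ell q_1)$ for any linear form $\ell$. The separate terms are thus not rational functions of the quintic, and adjoining them is not birational. Can Proposition \ref{birat} be extended to allow ambiguities of this kind, which come from Koszul relations?

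\end{document}
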